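# A constant spectral gap forces a 1-factorization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $C$ such that every regular graph of even order with edge expansion at least $C$ has a 1-factorization. In particular, a $d$-regular graph of even order has chromatic index $d$ whenever $\lambda_2\le d-2C$. This is optimal up to the value of the constant. The best previous spectral condition was $\max\{\lambda_2,-\lambda_n\}\le d/12$, for large $d$.

## 1. Introduction

All graphs are finite and simple. A *1-factorization* is a partition of the edge set into perfect matchings. A $d$-regular graph has one exactly when its chromatic index is $d$. Let $d=\lambda_1\ge\dots\ge\lambda_n$ be the adjacency eigenvalues, and put $\lambda=\max\{\lambda_2,-\lambda_n\}$.

Rosa asked whether eigenvalues give information about the chromatic index of a strongly regular graph. In response, Cioabă, Guo and Haemers [CGH] conjectured that every connected strongly regular graph of even order, other than the Petersen graph, has a 1-factorization. They proved this for large order, except for block graphs of Steiner 2-designs and their complements.

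For a single perfect matching, a constant spectral gap suffices. Brouwer and Haemers [BH] showed that a $d$-regular graph of even order has $\lfloor(d-\lambda_2+1)/2\rfloor$ edge-disjoint perfect matchings. The known conditions for a full 1-factorization are much stronger. For even $n$ and large $d$, each of the following suffices.

- $\lambda\le d^{1-\varepsilon}$, by Ferber and Jain [FJ].
- $\lambda\le d/12$, by Ferber, Frederickson, Mao, Yepremyan and Zhu [FFMYZ]. To our knowledge this is the best previous spectral condition.
- Robust expansion with $d$ linear in $n$, by Kühn and Osthus [KO].
- $d\ge 2\lceil n/4\rceil-1$, by Csaba, Kühn, Lo, Osthus and Treglown [CKLOT]. Chen, Folz and Shan [CFS] recently extended this to $d\ge2\lfloor n/10\rfloor$ for graphs without an overfull subgraph.

We show that a constant gap suffices here too. Let $\partial_G(S)$ be the number of edges with exactly one end in $S$, and put
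$$h(G)=\min_{0<|S|\le n/2}\frac{\partial_G(S)}{|S|}.$$
This quantity is not normalized by the degree.

**Theorem 1.** *There is an absolute constant $C$ such that every regular graph $G$ of even order with $h(G)\ge C$ has a 1-factorization.*

**Corollary 2.** *Let $G$ be a $d$-regular graph of even order.*

1. *If $d-\lambda_2\ge2C$, then $G$ has a 1-factorization.*
2. *Any $k\le(d-\lambda_2)/2-C$ edge-disjoint perfect matchings of $G$ extend to a 1-factorization.*
3. *With finitely many exceptions, if $G$ is connected and strongly regular, then it has a 1-factorization.*

*Proof.* It is standard that $h(G)\ge(d-\lambda_2)/2$, and deleting a perfect matching lowers $h$ by at most 1. This gives (1) and (2).

A connected strongly regular graph of even order has integer eigenvalues, with $\lambda_n\le-2$ and $d+\lambda_2\lambda_n>0$. Hence $\lambda_2<d/2$. Since $n\le d^2+1$, (3) follows. ∎

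No assumption is made on $\lambda_n$, and $\lambda_2/d$ may tend to 1. We do not compute $C$, so finitely many cases of the conjecture of [CGH] remain open.

**Sharpness.** For even $d\ge4$, take two copies of $K_{d+1}$ minus a matching of size $(d-2)/2$, and join each deficient vertex to its twin. Every perfect matching uses one of the $d-2$ joining edges, so there is no 1-factorization.

The Laplacian spectrum is the union of the spectra of $L_0$ and $L_0+2\Pi$. Here $L_0$ is the Laplacian of one half, and $\Pi$ projects onto its deficient vertices. The nonzero eigenvalues of $L_0$ are at least $d-1$, so $d-\lambda_2\to2$ as $d\to\infty$. Thus a gap of constant order is necessary even for large degree.

**Method.** As in [PR, FJ, FFMYZ], we use a bipartite subgraph to absorb other edges and finish with König's theorem. Random bisections create degree errors of order $\sqrt d$, which constant edge expansion cannot in general repair. We therefore make every choice by discrepancy rounding, controlling all cuts at once. Section 3 develops this rounding, Section 4 constructs the bipartite subgraph, and Sections 5 and 6 carry out the absorption.

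**Notation.** Implied constants are absolute. For $z\in\mathbb R^V$ put $z(S)=\sum_{v\in S}z(v)$. Products of vectors are pointwise. For an edge weighting $x$, we write $\deg_x(v)$ for the weighted degree and $\partial_x(S)$ for the weight of the cut. Graphs and edge sets are identified with their indicator weightings. A subset of $V$ is *nontrivial* if it is neither $\emptyset$ nor $V$.

## 2. Simultaneous rounding

We write $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms.

**Theorem 3.** *Let $v_1,\dots,v_m$ be real vectors with $\|v_i\|_2\le1$. Let $A_1,\dots,A_m$ be real symmetric matrices with $\|A_i\|_F\le1$ and $\sum A_i^2\preceq I$. Then there are signs $\xi_i$ such that $\|\sum\xi_iv_i\|_\infty\le60$ and $\|\sum\xi_iA_i\|\le360$.*

This combines the Komlós bound of Guo, Fang and Lu [GFL] with a Kadison–Singer type bound [MSS]. It follows by the methods of Akbas and Sra [AS1, AS2] and Karingula and Lovett [KL], and we claim no novelty for it. We need the same signs in both conclusions, so we give a full proof in the appendix.

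**Lemma 4.** *Let $0<\varepsilon\le1$. Consider finitely many random pairs $(v_i,B_i)$, each taking finitely many values, with*
$$\|v_i\|_2\le1,\qquad 0\preceq B_i\preceq\varepsilon I,\qquad \operatorname{tr}B_i\le1,\qquad \sum\mathbb EB_i\preceq I.$$
*One can choose a value of each pair so that*
$$\Big\|\sum(v_i-\mathbb Ev_i)\Big\|_\infty=O(1),\qquad \Big\|\sum(B_i-\mathbb EB_i)\Big\|=O(\sqrt\varepsilon).$$

*Proof.* We round one binary digit at a time, as in [LSV]. By approximation, assume that all probabilities are dyadic and that $b=\max\{1,\|\sum\mathbb EB_i\|\}\le2$.

Suppose all probabilities are multiples of $2^{-k}$, with $k\ge1$. For each $i$, pair up the values whose probabilities are odd multiples of $2^{-k}$. The resulting pairs $(v,B),(v',B')$ satisfy
$$\|B-B'\|_F^2\le2\varepsilon,\qquad \sum(B-B')^2\preceq2\varepsilon\sum(B+B')\preceq2^{k+1}\varepsilon b\,I.$$
Within each pair, move probability $2^{-k}$ in the direction given by Theorem 3. All probabilities become multiples of $2^{-k+1}$. The expected vector sum changes by $O(2^{-k})$, and the expected matrix sum by $O(2^{-k/2}\sqrt{\varepsilon b})$.

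Thus $b$ grows by a factor $1+O(2^{-k/2})$ and stays bounded. Iterate down to $k=1$ and sum the errors. ∎

In applications, $v_i$ is a concatenation of vectors and $B_i$ is block diagonal, with $O(1)$ nonzero pieces in each outcome. To *track* a vector or scalar *at scale $a$* means that its Euclidean norm is always $O(a)$ and that we include it, divided by $a$, in $v_i$. Its sum then differs from its expectation by $O(a)$ in every coordinate. To track a quadratic form means to include its matrix as a block of $B_i$.

## 3. Rounding with control of all cuts

We need a class of graphs that includes two expanders joined by sufficiently many edges. Let $h\ge1$. A graph $\Gamma$ on $V$ is *$(d,h)$-robust* if its degrees lie in $[d/5,d]$ and there is a partition $V=Z_1\cup Z_2$ with the following property. Put
$$\mathcal E(f;s_1,s_2)=\|f-s_11_{Z_1}-s_21_{Z_2}\|_2^2+d(s_1-s_2)^2.$$
For every $S\subseteq V$ we require
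$$h\,\mathcal E(1_S;s_1,s_2)\le\partial_\Gamma(S)\quad\text{for some }s_1,s_2\in\{0,1\}.\tag{1}$$

A $d$-regular graph $G$ with $h(G)\ge h$ is $(d,h)$-robust, with $Z_2=\emptyset$. A robust graph is connected and has $h\le d$. Also,
$$\partial_\Gamma(S)\le hd/10\quad\Longrightarrow\quad\min\{|S|,|V\setminus S|\}\le10\,\partial_\Gamma(S)/d.\tag{2}$$
Indeed, (1) forces $s_1=s_2$, so one side has at most $d/10$ vertices. Each of them has at least $d/10$ neighbours on the other side.

Fix a $(d,h)$-robust graph $\Gamma$ for this section. Define the quadratic forms
$$L_{uv}(f)=(f(u)-f(v))^2,\qquad L_\Gamma=\sum_{e\in E(\Gamma)}L_e,\qquad Q_N(f)=\min_{t\in\mathbb R}\sum_{u\in N}(f(u)-t)^2.$$
For all $N,S\subseteq V$,
$$Q_N(1_S)\le\min\{|N\cap S|,|N\setminus S|\}\le2Q_N(1_S).\tag{3}$$
Also $\sum_vQ_{N_J(v)}\preceq2L_\Gamma$ for every subgraph $J$ of $\Gamma$.

We regard forms as operators on $\mathbb R^V/\mathbb R1_V$, using the inner product with squared norm
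$$\Lambda(f)=L_\Gamma(f)+h\min_{s_1,s_2\in\mathbb R}\mathcal E(f;s_1,s_2).$$
Then $L_\Gamma\preceq I$ and $\Lambda(1_S)\le2\partial_\Gamma(S)$. An error of operator norm $\delta$ therefore changes the value of a form at $1_S$ by at most $2\delta\,\partial_\Gamma(S)$.

**Lemma 5.** *For all $u,v\in V$, the form $L_{uv}$ has norm and trace $O(1/d)$. If $|N|\le d$, then $\|Q_N\|\le2/h$ and $\operatorname{tr}Q_N=O(1)$. Every nontrivial $S$ has $\partial_\Gamma(S)=\Omega(d)$.*

*Proof.* Let $\Lambda(f)=1$. Write $f=g+s_11_{Z_1}+s_21_{Z_2}$ with $\|g\|_2^2+d(s_1-s_2)^2\le1/h$. Let $\bar f(u)$ be the average of $f$ over $N_\Gamma(u)$. By Cauchy–Schwarz,
$$|f(u)-\bar f(u)|\le\sqrt{5/d},\qquad|\bar f(u)-\bar f(v)|\le2\sqrt{5/d}\,\|g\|_2+|s_1-s_2|=O(d^{-1/2}).$$
This proves the claim for the rank-one form $L_{uv}$. Applying it to $1_S$ gives the last claim.

Taking $t=s_1$ gives $Q_N(f)\le2/h$. Finally, $Q_N\preceq\sum_{u\in N}L_{uv}$ for any fixed $v$, which bounds the trace. ∎

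The next lemma reduces the control of $z(S)$, for all $S$, to one vector balancing problem. The factor $1/\sqrt h$ is what later makes constant expansion sufficient.

**Lemma 6.** *There is a linear map $\Phi$ on $\mathbb R^V$ such that, writing $\|z\|_*=\|\Phi z\|_\infty$, we have for all $z$ and $S$*
$$\|\Phi z\|_2=O\big(\|z\|_2+\|z\|_1/\sqrt h\big),\qquad|z(S)|\le O\big(\|z\|_*\,\partial_\Gamma(S)/d\big)+|z(V)|.$$

*Proof.* We first find a thin spanning tree, as in [HO]. Let $D$ be a large constant. If $d\ge D$, keep each edge $e$ with probability $p=D/d$, and track $L_e/p$ when it is kept. Lemmas 4 and 5 give a subgraph whose cuts all lie between $p\partial_\Gamma/2$ and $3p\partial_\Gamma/2$. If $d<D$, take $\Gamma$ itself. In either case the subgraph is connected, and a spanning tree of it has all cuts of size $O(\partial_\Gamma(S)/d)$.

Order the vertices by their first appearance in a walk around this tree, and restrict the order to $Z_1$ and $Z_2$. For nontrivial $S$, each of the sets $Z_j\cap S$ and $Z_j\setminus S$ is then a union of $O(\partial_\Gamma(S)/d)$ intervals of $Z_j$.

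Let $s$ be the power of two in $(d/(2h),d/h]$. A *block* is a dyadic interval of length at most $s$ in $Z_1$ or $Z_2$. Given $z$, put
$$y(v)=\sum_{u\in N_\Gamma(v)}\frac{z(u)}{\deg_\Gamma(u)}.$$
Then $y(V)=z(V)$ and
$$\|y\|_1\le\|z\|_1,\qquad\|y\|_2\le\sqrt{5/d}\,\|z\|_1,\qquad|z(S)-y(S)|\le10\|z\|_\infty\,\partial_\Gamma(S)/d.$$

The coordinates of $\Phi z$ are those of $z$, the number $y(Z_1)/\sqrt h$, and the numbers $(s/|I|)^{1/4}y(I)$ for all blocks $I$. The blocks of length $m$ contribute at most $\sqrt{sm}\,\|y\|_2^2$ to $\|\Phi z\|_2^2$. Summing over $m=1,2,4,\dots,s$ gives $O(s\|y\|_2^2)=O(\|z\|_1^2/h)$. This proves the first bound.

For the second, we may assume $S$ is nontrivial. Take $s_1,s_2$ from (1), and let $T_j=\{v\in Z_j:1_S(v)\ne s_j\}$. Then
$$y(S)=s_2z(V)+(s_1-s_2)y(Z_1)\pm y(T_1)\pm y(T_2).$$
If $s_1\ne s_2$, then $\partial_\Gamma(S)\ge hd$. So the second term is at most $\|z\|_*\partial_\Gamma(S)/d$ in absolute value.

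Split each interval of $T_j$ into blocks, using at most two of each length less than $s$. These short blocks contribute $O(\|z\|_*)$ per interval. There are at most $|T_j|/s\le2\partial_\Gamma(S)/d$ blocks of length $s$, and each contributes at most $\|z\|_*$. The bound follows. ∎

Given signs $\sigma:V\to\{\pm1\}$, call an edge *crossing* if its ends have opposite signs. For a nonnegative weighting $x$ of crossing edges, define the *flux*
$$\phi_x(S)=\sum_{v\in S}\sigma(v)\deg_x(v).$$
Edges inside $S$ cancel in this sum, so $|\phi_x(S)|\le\partial_x(S)$.

**Lemma 7.** *Let $1/d\le p\le1$. Let $p_1,\dots,p_t$ be weightings of the crossing edges of $\Gamma$ with values in $[0,p]$ and $\sum p_i\le1$. There are disjoint edge sets $E_i\subseteq\operatorname{supp}p_i$ such that, for all $i$ and $S$,*
$$|\partial_{E_i}(S)-\partial_{p_i}(S)|=O(\sqrt{p/d})\,\partial_\Gamma(S),\qquad|\phi_{E_i}(S)-\phi_{p_i}(S)|=O(1/d)\,\partial_\Gamma(S).$$
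*In particular, $\deg_{E_i}=\deg_{p_i}+O(1)$.*

*Proof.* Assign each edge $e=uv$, where $\sigma(u)=1$, to $E_i$ with probability $p_i(e)$. In that event, track $\Phi(1_u-1_v)$ at scale 1 and the form $L_e/p$, in blocks reserved for $i$. Apply Lemma 4 with $\varepsilon=1/(pd)$, and then Lemma 6. ∎

## 4. A regular bipartite subgraph

A subgraph $J$ of $\Gamma$ with vertex set $U$ is *$c$-faithful* if every $S\subseteq U$ has an extension $\widehat S\subseteq V$ with
$$\widehat S\cap U=S,\qquad\partial_\Gamma(\widehat S)\le c\,\partial_J(S).$$

Put $r=\lfloor d/4\rfloor$. A *$(d,h,K)$-reserve* is a spanning subgraph $J$ of a $(d,h)$-robust graph $\Gamma$, together with signs $\sigma$ and a partition of $V$ into one or two nonempty *cells*, such that:

- every edge of $J$ is crossing and lies within a cell;
- $d/50\le\deg_J(v)\le r$ for all $v$, and $\sum_v(r-\deg_J(v))\le Kd$;
- $J[U]$ is 200-faithful in $\Gamma$ for each cell $U$.

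**Proposition 8.** *Let $h_1\ge1$, and let $h$ be sufficiently large in terms of $h_1$. Let $G$ be a $d$-regular graph of even order with $h(G)\ge h$. Let $(X,Y)$ be a maximum cut, put $\tau=1_X-1_Y$, and call the edges inside $X$ or $Y$ internal.*

*Then there are signs $\sigma$ with $\sigma(V)=0$ and an $r$-regular spanning subgraph $R$ of crossing edges such that $h(G-R)\ge h(G)/20$ and one of the following holds.*

*(I) $R$ is a $(d,h_1,0)$-reserve with one cell.*

*(II) $G$ has at most $200h_1d$ internal edges, and $R[V_1]\cup R[V_2]$ is a $(d,h,400h_1)$-reserve with cells $V_1=\{\sigma=\tau\}$ and $V_2=\{\sigma=-\tau\}$.*

*Proof.* Put $\eta=h^{-1/4}$, and recall that $d\ge h$. Let $G^*=G[X,Y]$, with neighbourhoods $N^*(v)$. Switching the sides of the vertices of a set $S$ cannot enlarge the cut, so
$$\partial_{G^*}(S)\ge\partial_G(S)/2\quad\text{for all }S.\tag{4}$$

**Step 1: a six-partite regular weighting.** Split each of $X$ and $Y$ into three classes, minimizing the number of edges within classes. Call these edges *dropped*. By minimality, at most a third of the internal edges at any vertex are dropped. Hence, for $g\in\mathbb R^V$,
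$$\sum_{uv\text{ dropped}}|g_u+g_v|\le\frac13\sum_{uv\text{ internal}}(|g_u|+|g_v|)\le\frac13\sum_{uv\text{ internal}}(|g_u+g_v|+|g_u-g_v|).$$
Integrating (4) over the level sets of $\tau g$ gives
$$\sum_{uv\text{ internal}}|g_u-g_v|\le\sum_{uv\in G^*}|g_u+g_v|.$$
So the dropped edges carry at most a third of $\sum_{uv\in G}|g_u+g_v|$. Equivalently, they carry at most half as much as the other edges.

By the separation theorem, the degree vector of the dropped edges is therefore a combination $\sum t_{uv}(1_u+1_v)$ over the other edges, with $|t_{uv}|\le1/2$. Put $w_{uv}=1+t_{uv}\in[1/2,3/2]$ on those edges, and $w_{uv}=0$ on all other pairs. Then $\deg_w=d$, and $w$ vanishes within each class.

**Step 2: the signs.** We use Section 3 with $\Gamma=G$. Process the six classes in turn, those in $Y$ first. For each class, apply Lemma 4 to uniformly random signs $\sigma(v)$. Write $u<v$ if $u$ is in an earlier class than $v$, and put
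$$w_v=(w_{uv})_{u\in V},\qquad z_v=\sum_{u<v}w_{uv}\sigma(u)\big(\tau(u)1_u+\tau(v)1_v\big).$$
Track $\sigma(v)$ times each of the following:

- the scalar 1, at scale 1;
- the vectors $1_{N^*(v)}$ and $w_v$, at scale $\sqrt d$;
- the scalar $\sum_{u<v,\ \tau(u)=\tau(v)}w_{uv}\sigma(u)$, at scale $\sqrt d$;
- the vectors $\Phi w_v$ and $\Phi z_v$, at scale $d/\sqrt h$.

To see that these scales are valid, note that tracking $w_u$ in a class $P$ gives
$$\sum_{u\in P}w_{uv}\sigma(u)=O(\sqrt d)\quad\text{for every }v.\tag{5}$$
Applied to the earlier classes, this bounds the third item. It also gives $\|z_v\|_2=O(\sqrt d)$ and $\|z_v\|_1=O(d)$, so Lemma 6 bounds the fourth.

Superscripts $\pm$ denote the parts of $X$ and $Y$ with the given sign. For $y\in Y$ put $Q_y=Q_{N^*(y)}$, and for $x\in X$ put $Q_x^\pm=Q_{N^*(x)\cap Y^\pm}$. We also track the forms $(1+\sigma(y))Q_y$ and $(1+\sigma(x))Q_x^\pm$.

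Let $b=\sum_v\sigma(v)w_v$. Then $\sum_v\sigma(v)z_v=\tau\sigma b$. Let $q_X$ and $q_Y$ be the sums of $w_{uv}\sigma(u)\sigma(v)$ over the edges inside $X$ and $Y$, respectively. We obtain $\sigma(V)=O(1)$ and
$$\sigma(N^*(v)),\ q_X,\ q_Y=O(\sqrt d),\qquad\|b\|_*,\ \|\tau\sigma b\|_*=O(\eta d),\tag{6}$$
$$\Big\|\sum_{y\in Y}\sigma(y)Q_y\Big\|,\ \Big\|\sum_{x\in X}\sigma(x)Q_x^\pm\Big\|=O(\eta).\tag{7}$$

By (4) and (6), each $N^*(v)$ contains at least $d/5$ vertices of each sign. Since $|V|$ is even, we can change $O(1)$ signs in $X$ to make $\sigma(V)=0$. By (5), each change alters $q_X$ by $O(\sqrt d)$. It alters $b$ and $\tau\sigma b$ by vectors of $\ell_2$-norm $O(\sqrt d)$ and $\ell_1$-norm $O(d)$. It alters the sums in (7) by $O(1/h)$ in norm. Thus (5)–(7) remain true.

**Step 3: the crossing graph.** Let $H$ consist of the crossing edges of positive weight. Put
$$H_1=H[V_1]=G^*[X^+,Y^-],\qquad H_2=H[V_2]=G^*[X^-,Y^+].$$
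Both graphs have minimum degree at least $d/5$. The edges of $H$ between $V_1$ and $V_2$ are exactly its internal edges.

We claim that $H_1$ and $H_2$ are 20-faithful in $G$. By symmetry consider $S\subseteq V_1$, and let $k=\partial_{H_1}(S)$. Extend $S$ to $\widehat S$ in two stages. First place each $x\in X^-$ with the majority of $N^*(x)\cap Y^-$. Then place each $y\in Y^+$ with the majority of $N^*(y)$. Put $a=\partial_G(\widehat S)$.

By (3) and (7), the number of cut edges between $X^-$ and $Y^-$ is at most
$$2\sum_{x\in X^-}Q_x^-(1_{\widehat S})\le2\sum_{x\in X^+}Q_x^-(1_{\widehat S})+O(\eta a)\le2k+O(\eta a).$$
So at most $3k+O(\eta a)$ cut edges of $G^*$ meet $Y^-$. The same argument with the forms $Q_y$ shows that at most $6k+O(\eta a)$ meet $Y^+$. By (4), $a\le18k+O(\eta a)$, which proves the claim.

From now on restrict $w$ to $H$. Its degree at $v$ is $(d-\sigma(v)b(v))/2$, so $\phi_w(S)=(d\sigma(S)-b(S))/2$. We have
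$$b1_{V_j}=(b\pm\tau\sigma b)/2,\qquad b(V)=0,\qquad(\tau\sigma b)(V)=2q_X-2q_Y.$$
Apply Lemma 6 to $b1_{V_j}$ and the extension of $S\cap V_j$. This gives
$$\phi_w(S)=d\sigma(S)/2+O\big(\eta\,\partial_{H_1\cup H_2}(S)+\sqrt d\big).$$

If $\partial_H(V_1)<d^{3/4}$, delete the edges between $V_1$ and $V_2$ from $H$ and $w$. The additive error then becomes $O(d^{3/4})$.

By faithfulness and Lemma 5, a set that splits $V_1$ or $V_2$ has $\partial_H(S)=\Omega(d)$. So, with or without the deletion, the additive error is $O(d^{-1/4})\partial_H(S)$ whenever $\partial_H(S)>0$. If $\partial_H(S)=0$, then $\phi_w(S)=0$, and the estimate forces the integer $\sigma(S)$ to vanish. Hence, for every $S$,
$$\phi_w(S)=d\sigma(S)/2+O(\eta)\,\partial_H(S),\qquad|\sigma(S)|=O(\partial_H(S)/d).\tag{8}$$

**Step 4: the two cases.** Suppose first that $\partial_H(V_1)\ge22h_1d$. We show that $H$ is $(d,h_1)$-robust with $Z_j=V_j$. Given $S$, let $s_j$ be the majority value of $1_S$ on $V_j$. Let $T$ be the set of vertices where $1_S$ differs from the corresponding majority value. Faithfulness gives $h|T|\le20\partial_H(S)$, so $h_1|T|\le\partial_H(S)/2$.

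It remains to show that $\partial_H(S)\ge2h_1d$ when $s_1\ne s_2$. If this fails, then $|T|\le40h_1d/h\le d/10$. The minimum degree of $H_1\cup H_2$ now gives
$$|T|d/10\le\partial_{H_1\cup H_2}(T)\le\partial_H(S)<2h_1d.$$
But then $\partial_H(S)\ge\partial_H(V_1)-d|T|>2h_1d$, a contradiction. In this case set $\Gamma=H'=H$, with the single cell $V$. This will give (I).

Otherwise set $\Gamma=G$ and $H'=H_1\cup H_2$, with cells $V_1,V_2$. If $G$ has $m$ internal edges, their total weight in Step 1 is at least $m/3$. By (6), the crossing ones have weight at least $m/6-O(\sqrt d)$. That weight is at most $33h_1d$, so $m\le200h_1d$. This will give (II).

**Step 5: the regular subgraph.** In each cell, consider the following three weightings of $H'$:
$$p_1=w/2-1/8,\qquad p_2=1/4,\qquad p_0=7/8-w/2.$$
Each is at least $1/8$, and their sum is 1. By Lemma 7 and faithfulness, there are disjoint sets $E_0,E_1,E_2\subseteq H'$ with
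$$\partial_{E_i}(S)\ge\partial_{H'}(S)/10,\qquad\phi_{E_i}(S)=\phi_{p_i}(S)+O(\partial_H(S)/d).\tag{9}$$

Define $x=1$ on $E_1$, $x=1/2$ on $E_2$, $x=w/2$ on $H-H'$, and $x=0$ elsewhere. Let $E'=E_2\cup(H-H')$. By (8) and (9),
$$|\phi_x(S)-r\sigma(S)|=O(\eta)\,\partial_H(S)\le\partial_{E'}(S)/4\quad\text{for all }S.$$
By the max-flow min-cut theorem, we can change $x$ by at most $1/4$ on each edge of $E'$ so that every weighted degree equals $r$. All weights stay in $[0,1]$. Integrality of bipartite flows then gives an $r$-regular spanning subgraph $R$ with $E_1\subseteq R\subseteq H-E_0$.

By (9), $R\cap H'$ has minimum degree at least $d/50$ and is 200-faithful on each cell. Its total degree deficiency is 0 in case (I) and at most $400h_1d$ in case (II).

Finally, $G-R$ contains $E_0$ and $G^*-H'$. Hence $\partial_{G-R}\ge\partial_{G^*}/10\ge\partial_G/20$. ∎

## 5. Extending matchings with a reserve

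Let $J\subseteq\Gamma$ be a $(d,h,K)$-reserve. For $W\subseteq V$ and a cell $U$, put
$$b_{W,U}=\sum_{u\in W\cap U}\sigma(u)1_{N_J(u)}.$$
This vector is supported on $U$, where $b_{W,U}(v)=-\sigma(v)|N_J(v)\cap W|$.

Call $W$ *$(\delta,M)$-sparse* if the following hold for all vertices $v$, sets $S\subseteq V$ and cells $U$:

- **(S1)** $|N_J(v)\cap W|\le\delta d$;
- **(S2)** $\sum_{u\in W}Q_{N_J(u)}(1_S)\le\delta\,\partial_\Gamma(S)$;
- **(S3)** $|b_{W,U}(S)|\le\delta\,\partial_\Gamma(S)+Md$.

The parameters add under disjoint unions. By Lemma 5, a single vertex is $(4/h,1)$-sparse.

**Lemma 9.** *For all $K,M\ge0$ there is $D=D(K,M)$ with the following property. Suppose that $h\ge D$ and $t\le d/D$. Let $W_1,\dots,W_t$ be $(10^{-4},M)$-sparse sets with $\sigma(U\setminus W_i)=0$ for all $i$ and all cells $U$. Then the graphs $J-W_i$ have pairwise edge-disjoint perfect matchings.*

*Proof.* Put $p=D/d$. Apply Lemma 7 to the weightings that give weight $p$ to each edge of $J[U\setminus W_i]$, one for each pair $(i,U)$.

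Fix such a pair. Write $W=W_i\cap U$, $J'=J[U\setminus W]$ and $b=b_{W,U}$, and let $H\subseteq J'$ be the selected graph. By (S1), $H$ has minimum degree at least $D/100-O(1)$. It suffices to show that $H$ has a perfect matching.

Suppose it does not. Hall's theorem gives a set $T$ of positive vertices such that $S=T\cup N_H(T)$ has $\sigma(S)>0$. Every edge of $H$ leaving $S$ has its negative end in $S$, so
$$\phi_H(S)+\partial_H(S)=0.\tag{10}$$

Choose $S'$ with $S\subseteq S'\subseteq S\cup W$ to minimize $k=\partial_J(S')$. Extend $S'$ to $\widehat S\subseteq V$ with $\partial_\Gamma(\widehat S)\le200k$. By minimality, each vertex of $W$ lies on the same side as at least half of its $J$-neighbours. So (3) and (S2) show that at most $0.04k$ of the $k$ cut edges meet $W$. Hence $\partial_{J'}(S)\ge0.96k$.

Next, $b(S)=b(\widehat S)+\phi_{J[W]}(S')$. By (S3), it follows that $|b(S)|\le0.06k+Md$. Therefore
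$$\phi_{J'}(S)=\sum_{v\in S}\sigma(v)\deg_J(v)+b(S)\ge r\sigma(S)-0.06k-(K+M)d.$$
Combining these bounds with (10) and Lemma 7, applied at $\widehat S$, gives
$$0=\frac{\phi_H(S)+\partial_H(S)}p\ge0.9k-O(k/\sqrt D)-(K+M)d.$$
For large $D$ this implies $k\le2(K+M)d$. By (2), one of $S$ and $(U\setminus W)\setminus S$ has at most $4000(K+M)$ vertices.

However, $S$ contains the whole $H$-neighbourhood of any vertex of $T$. The other set has negative $\sigma$-sum, so it contains a negative vertex, and hence the whole $H$-neighbourhood of that vertex. For large $D$, this contradicts the minimum degree of $H$. ∎

**Lemma 10.** *There is an absolute constant $c_0\ge8$ such that, for every $K'\ge1$, there is $M=M(K')\ge1$ with the following property. Suppose that $h\ge M$ and $\ell\ge1$. Let $\mathcal U$ be an indexed family of vertex sets of size at most 8. Suppose that each vertex lies in at most $\ell$ of them, and that*
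$$\sum_{I\in\mathcal U}|I|\ge\ell(|V|-K').$$
*Let $\omega:V\to[0,1]$ satisfy $\omega(V)\le K'$. Then $\mathcal U$ can be partitioned into at most $M\ell$ classes of pairwise disjoint sets, such that the union $W$ of each class is $(10^{-5},M)$-sparse and has $\omega(W)\le c_0$.*

*Proof.* Put $p=\min\{10^{-6},1/K'\}$ and $t=\lceil\ell/p\rceil$. Assign each $I\in\mathcal U$ to one of $t$ classes uniformly at random. In blocks reserved for the chosen class, track:

- $1_I$ and $\omega(I)$, at scale 1;
- $\sum_{u\in I}1_{N_J(u)}$, at scale $\sqrt d$;
- the form $\sum_{u\in I}Q_{N_J(u)}$;
- for each cell $U$, the vector $\Phi b_{I,U}$ at scale $d/\sqrt h$, and the scalar $b_{I,U}(V)$ at scale $d$.

Let $m(v)$ count the sets containing $v$ in a given class. Then $\mathbb Em=\ell/t-e$ for a vector $e\ge0$ with $e(V)\le1$. Lemma 4 gives an assignment in which every class has
$$m(v)=O(1),\qquad\sum_vm(v)\omega(v)=O(1),\qquad m(N_J(v))\le pd+O(\sqrt d),$$
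$$\sum_um(u)Q_{N_J(u)}(1_S)\le\big(2p+O(h^{-1/2})\big)\partial_\Gamma(S).$$

Let $b$ be the sum of the vectors $b_{I,U}$ over the class. Since $b_{V,U}(S)=-\phi_{J[U]}(S)$, we have $|\mathbb Eb(S)|\le p\,\partial_\Gamma(S)+d$. Lemma 6 therefore gives
$$|b(S)|\le\big(p+O(h^{-1/2})\big)\partial_\Gamma(S)+O(d).\tag{11}$$

It remains to make the sets in each class disjoint. Join two members of $\mathcal U$ if they intersect and lie in the same class. This conflict graph has maximum degree $O(1)$, so its edges split into $O(1)$ matchings.

For each matching in turn, split every current class in two. A matched pair lying in the same class is separated, in either way with probability $1/2$. Every other set goes to either half with probability $1/2$. Apply Lemma 4, tracking only the last item in the list above. Each new $b(S)$ is half the old one, up to an error $O(h^{-1/2})\partial_\Gamma(S)+O(d)$.

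Thus (11) persists through the $O(1)$ rounds. The other bounds pass to subclasses automatically. We end with $O(t)$ classes and no conflicts, which proves the lemma for large $M$. ∎

## 6. Proof of Theorem 1

Using the functions $D$ and $M$ from Lemmas 9 and 10, put
$$h_1=\max\{M(1),D(0,M(1))\},\qquad K=400h_1,\qquad\theta=\frac1{200c_0},\qquad K'=\frac{16K}\theta.$$
Choose $\varepsilon>0$ sufficiently small and $h$ sufficiently large in terms of these constants. Choose $m$ with $(4/5)^m\le\varepsilon$, and put $C=20^mh$.

Let $G$ be $d$-regular, of even order, with $h(G)\ge C$. Apply Proposition 8 successively $m$ times, each time removing the regular bipartite graph it provides. The remaining graph $F$ is $\ell$-regular, with
$$h\le h(F)\le\ell\le\varepsilon d.$$
Let $R,\sigma,X,Y,\tau$ come from the first application, where we take $|X|\ge|Y|$.

It suffices to find edge-disjoint perfect matchings of $R\cup F$ that cover $F$. What remains of $R$ is then regular and bipartite, as are the other removed graphs, and König's theorem factorizes all of them.

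Call an edge *positive* or *negative* if both of its ends have that sign. Since $F$ is regular and $\sigma(V)=0$, it has equally many positive and negative edges. A *unit* is a matching of at most four edges of $F$ whose vertex set has $\sigma$-sum zero.

**Case (I).** Pair the positive edges of $F$ with the negative edges, and let each crossing edge stand alone. This partitions $E(F)$ into units, with each vertex in exactly $\ell$ of them.

Apply Lemma 10 to their vertex sets, with $J=R$, parameter 1 and $\omega=0$. It partitions $E(F)$ into at most $M(1)\varepsilon d$ matchings. Their vertex sets $W_i$ are $(10^{-5},M(1))$-sparse and satisfy $\sigma(W_i)=0$. Lemma 9 extends them to edge-disjoint perfect matchings using edges of $R$.

**Case (II).** Let $J=R[V_1]\cup R[V_2]$, and write $\tau(V)=2\rho$, where $\rho\ge0$ is an integer. Every $k$-regular spanning subgraph of $G$ has exactly $k\rho$ more edges inside $X$ than inside $Y$. In particular, $\rho\le K$.

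We have $\sigma1_{V_1}=(\sigma+\tau)/2$ and $\sigma1_{V_2}=(\sigma-\tau)/2$. So the balance condition in Lemma 9 is
$$\sigma(W_i)=0,\qquad\tau(W_i)=2\rho.\tag{12}$$

The number of internal edges of $R$ at $v$ is $r-\deg_J(v)$. Call $v$ *heavy* if this exceeds $\theta d$. There are at most $K/\theta$ heavy vertices. Call an edge of $F$ *plain* if it is not internal and has no heavy end. At most $Kd/2+K\ell/\theta\le Kd$ edges of $F$ are not plain.

Both cells have at least $d/50$ vertices, so $\partial_F(V_1)\ge hd/50$. Every plain edge between the cells is positive or negative. Since $F$ has equally many positive and negative edges, it has at least $hd/100-2Kd$ plain edges of each of these two kinds.

*Forming units.* Partition the non-plain edges into *seeds* as follows.

1. Choose $\ell\rho$ edges of $F[X]$, each as a separate seed. If $\rho\ge1$, include every edge of $F[X]$ with two heavy ends. This is possible since $\ell\ge h\ge(K/\theta)^2$.
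2. Pair the remaining edges of $F[X]$ with the edges of $F[Y]$.
3. Let every other non-plain edge be a separate seed.

Turn each seed into a unit by adding at most two unused plain edges. This can be done greedily, since at most $2Kd+6\ell$ plain edges are unavailable at any step. Group the remaining plain edges into units as in Case (I).

Every unit has $\tau$-sum $2q$, where $q\in\{0,1\}$ and $q\le\rho$. If $\rho\ge1$, the unit contains at most $q+1$ heavy vertices of $X$.

*Forming matchings.* At most $\ell\rho+K\ell/\theta\le2K\ell/\theta$ units have $q=1$ or contain a heavy vertex. Put each of them in a class by itself. Apply Lemma 10 with parameter $K'$ to the other units, taking
$$\omega(v)=\begin{cases}0&\text{if }v\text{ is heavy},\\ (r-\deg_J(v))/(\theta d)&\text{otherwise}.\end{cases}$$

Altogether, $E(F)$ is partitioned into $t\le(M(K')+K')\varepsilon d$ matchings. Their vertex sets satisfy
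$$\sigma(W_i)=0,\qquad\tau(W_i)=2q_i,\qquad0\le q_i\le\min\{1,\rho\},\qquad\omega(W_i)\le c_0.$$
If $\rho\ge1$, then $W_i$ contains at most $q_i+1$ heavy vertices of $X$.

*Balancing.* For $i=1,\dots,t$ in turn, we add $\rho-q_i$ unused edges of $R[X]$ to the $i$th matching, keeping it a matching. To see that this is possible, suppose $\rho>q_i$. The graph $R[X]$ has at least $r\rho$ edges. Of these:

- at most $(q_i+1)(r-d/50)$ meet heavy vertices of $W_i$;
- at most $c_0\theta d=d/200$ meet other vertices of $W_i$;
- at most $tK\le d/200$ have already been used.

More than $r(\rho-q_i-1)$ edges remain. They form a bipartite graph of maximum degree at most $r$. By König's theorem, they contain a matching of size $\rho-q_i$.

The added edges are crossing and do not belong to $J$. The enlarged vertex sets satisfy (12). Each is a $(10^{-5},M(K'))$-sparse set, possibly empty, together with at most $2K+8$ further vertices. It is therefore $(10^{-4},M(K')+2K+8)$-sparse.

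By the choice of $\varepsilon$ and $h$, Lemma 9 extends these $t$ matchings to edge-disjoint perfect matchings using edges of $J$. They cover $F$, which completes the proof. ∎

**Question.** Does $d-\lambda_2>2$ suffice? The Petersen graph has $d-\lambda_2=2$, and a positive answer would settle the remaining cases of the conjecture of [CGH].

## Appendix. Proof of Theorem 3

Notation here is independent of the rest of the paper. The first lemma and its proof are from [KL], where they are given for finitely supported distributions.

**Lemma A.** *Let $\zeta$ be an integrable random vector in a finite-dimensional space, with $d_{\rm TV}(\zeta,\zeta+6u_i)\le1/3$ for $i=1,\dots,m$. Then there are signs with $\mathbb E\zeta+\sum\xi_iu_i\in\mathcal K:=\operatorname{conv}\operatorname{supp}\zeta$.*

*Proof.* We induct on $m$, in all dimensions. The case $m=0$ is standard. Let $\mu^\pm$ be the laws of $\zeta\pm3u_m$. Add a coordinate, and place the measure $\frac12\max(\mu^+,\mu^-)$ at height 0 and $\frac12\min(\mu^+,\mu^-)$ at height 1.

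This is a probability measure with mean $(\mathbb E\zeta,\beta)$, where $\beta\ge1/3$. Sorting two numbers does not increase $\ell_1$-distance, so the measure satisfies the hypothesis for the vectors $(u_i,0)$, $i<m$. By induction, there are signs such that $(a,\beta)$ is a convex combination of its support points, where $a=\mathbb E\zeta+\sum_{i<m}\xi_iu_i$.

For a support point $x$ at height 0, at least one of $x\pm3u_m$ lies in $\mathcal K$. At height 1, both do, and these points have total weight $\beta$ in the combination. Hence $\{s:a+su_m\in\mathcal K\}$ contains a closed subinterval of $[-3,3]$ of length $6\beta\ge2$. Such an interval contains $1$ or $-1$. ∎

The determinant weight and weighted Poincaré method below follow [AS1, AS2]; see also [BK, CE].

Replace $A_i$ by $\frac1{10}\operatorname{diag}(A_i,-A_i)$. Now $\|A_i\|_F^2\le0.02$ and $\sum A_i^2\preceq0.01I$. For $x\in\mathbb R^m$ put
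$$M=\sum x_iA_i,\qquad Z=I+M,\qquad\Omega=\{x:Z\succ0\}.$$
On $\Omega$ we have $Z\prec2I$, and we define $R=Z^{-1}$ and $\Psi=\|x\|_2^2/2-3\log\det Z$. Let $x$ have density proportional to $e^{-\Psi}$ on $\Omega$. This distribution is symmetric.

Subscripts on $\Psi$ and on a function $F$ denote partial derivatives. With $B_i=R^{1/2}A_iR^{1/2}$,
$$\Psi_{ij}=\delta_{ij}+3\operatorname{tr}(B_iB_j).$$
Since $\nabla^2\Psi\succeq I$, the Brascamp–Lieb variance inequality [BL] gives $\operatorname{Cov}(x)\preceq I$. Hence $\mathbb EM^2\preceq0.01I$.

**Lemma B.** *The number $\kappa=\|\mathbb E(R\otimes R)\|$ is less than 2.*

*Proof.* For matrices $F,G$ define $\langle F,G\rangle_x=\operatorname{tr}(RFRG^{\mathsf T})$, with norm $|\cdot|_x$. For $a>0$, the set $\Omega_a=\{\Psi<a\}$ is a bounded convex domain with smooth boundary. We first show that smooth matrix-valued functions $F$ satisfy
$$\min_{c}\int_{\Omega_a}|F-c|_x^2\,e^{-\Psi}\le\sum_i\int_{\Omega_a}|F_i|_x^2\,e^{-\Psi},\tag{13}$$
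where $c$ ranges over constant matrices.

The formal adjoint of $\partial_i$ is $\partial_i^*G=-\partial_iG+\Psi_iG+A_iRG+GRA_i$. The Neumann operator $\sum\partial_i^*\partial_i$ has principal part $-\Delta$. It therefore has discrete spectrum, with eigenfunctions smooth up to the boundary. Its kernel consists of the constants. So it suffices to show that a nonconstant eigenfunction $F$ has eigenvalue $\lambda\ge1$.

Differentiate the eigenvalue equation in $x_j$, pair with $F_j$, sum over $j$, and integrate by parts. This gives
$$\lambda\int_{\Omega_a}\sum_j|F_j|_x^2e^{-\Psi}=\int_{\Omega_a}\Big(\sum_{i,j}|F_{ij}|_x^2+\Theta\Big)e^{-\Psi}-\int_{\partial\Omega_a}\sum_{i,j}\frac{\Psi_i\langle F_{ij},F_j\rangle_x}{\|\nabla\Psi\|_2}e^{-\Psi},$$
where, with $W_i=R^{1/2}F_iR^{1/2}$,
$$\Theta=\sum_{i,j}\Big(\Psi_{ij}\operatorname{tr}(W_iW_j^{\mathsf T})-\operatorname{tr}(B_iB_jW_iW_j^{\mathsf T})-\operatorname{tr}(W_iB_jB_iW_j^{\mathsf T})\Big).$$

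On the boundary, $\sum_i\Psi_iF_i=0$, so the gradient of each entry of $F$ is tangential. Differentiating this identity tangentially gives
$$-\sum_{i,j}\Psi_i\langle F_{ij},F_j\rangle_x=\sum_{i,j}\Psi_{ij}\langle F_i,F_j\rangle_x\ge0.$$
So the boundary contribution is nonnegative.

Let $T_{pqrs}=\sum_i(B_i)_{pq}(W_i)_{rs}$. The first sum in $\Theta$ equals $\sum_j|F_j|_x^2+3\|T\|_2^2$. The two subtracted sums are $\sum T_{pqrs}T_{qrps}$ and $\sum T_{rspq}T_{qrps}$. Each is at most $\|T\|_2^2$ by Cauchy–Schwarz. Thus $\Theta\ge\sum_j|F_j|_x^2$, so $\lambda\ge1$ and (13) holds.

Now let $U$ be a top eigenvector of the positive definite map $c\mapsto\mathbb E(RcR)$, with $\|U\|_F=1$. Apply (13) to $F=ZUZ$, normalize the measure, and let $a\to\infty$. The left side tends to
$$\mathbb E\operatorname{tr}(UZU^{\mathsf T}Z)-1/\kappa=1+\mathbb E\operatorname{tr}(UMU^{\mathsf T}M)-1/\kappa\ge0.99-1/\kappa.$$

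For the right side, note that $\|\mathbb ER\|\le\sqrt\kappa$, because $(\mathbb E\,u^{\mathsf T}Ru)^2\le\mathbb E(u^{\mathsf T}Ru)^2\le\kappa$ for unit vectors $u$. We have $F_i=A_iUZ+ZUA_i$, and $Z\prec2I$ gives
$$\sum_i\mathbb E|A_iUZ|_x^2\le2\sum_i\operatorname{tr}\big(U^{\mathsf T}A_i(\mathbb ER)A_iU\big)\le0.02\sqrt\kappa.$$
The same bound holds for $ZUA_i$. Therefore $0.99-1/\kappa\le0.08\sqrt\kappa$, which rules out $\kappa=2$.

This argument also applies to the matrices $sA_i$ for every $s\in[0,1]$. The function $(\det Z)^3R\otimes R$, extended by zero outside $\Omega$, is bounded and continuous in $(s,x)$. So $\kappa$ is continuous in $s$. It equals 1 at $s=0$ and never equals 2, so $\kappa<2$ at $s=1$. ∎

*Proof of Theorem 3.* The density of $x$, extended by zero, is $C^2$. Integration by parts and Lemma B give
$$\mathbb E\Psi_i^2=\mathbb E\Psi_{ii}\le1+3\kappa\|A_i\|_F^2\le4.$$
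Hence $d_{\rm TV}(x,x+e_i/6)\le\frac1{12}\mathbb E|\Psi_i|\le1/6$.

Let $y$ be independent of $x$, with independent coordinates of density $\frac1{60}\cos^2(\pi s/120)$ on $[-60,60]$. The logarithmic derivative of this density has mean zero and variance $(\pi/60)^2$. So $d_{\rm TV}(y,y+6v_i)\le3\pi/60<1/6$.

Apply Lemma A to $\zeta=(x,y)$ and $u_i=(e_i/36,v_i)$. We obtain signs with $\xi/36\in\overline\Omega$ and $\|\sum\xi_iv_i\|_\infty\le60$. For the original matrices, the first condition says that $\|\sum\xi_iA_i\|\le360$. ∎
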